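# Fractional Dehn twists force hypertightness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that every fractional Dehn twist coefficient of an open book is positive and that none has the form 1/n. This holds, for example, if all coefficients exceed 1. We prove that the supported contact structure is universally tight. Unless the monodromy is periodic, it has a Reeb flow with no contractible closed orbit. There is no restriction on the genus, the number of binding components, the reducibility of the monodromy, or the homology of the manifold. The range of coefficients is optimal. The proof extends Ito and Kawamuro's Euler characteristic count for essential open book foliations to singular discs.

## 1. Introduction

Let S be a compact connected oriented surface with ∂S ≠ ∅ and χ(S) < 0. An open book (S,φ) supports a contact structure ξ on a closed 3-manifold M. Each component C of ∂S has a fractional Dehn twist coefficient c(φ,C) ∈ ℚ. If ξ is tight, all these coefficients are nonnegative [HKM1].

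We study the converse problem. Which values of the coefficients force tightness for an arbitrary open book? Do they also force ξ to be *hypertight*, that is, to have a contact form with no contractible closed Reeb orbit? Closed orbits always include multiple covers.

### Results

By Nielsen–Thurston theory [FM], φ is freely isotopic to a map Φ that preserves a possibly empty family of disjoint reducing annuli. The complementary pieces have negative Euler characteristic. Call a piece *outer* if it meets ∂S. Each outer piece is invariant, and Φ is periodic or pseudo-Anosov on it.

Define an integer k(φ,C) as follows.

- If C lies in a pseudo-Anosov piece and has n prongs, put k(φ,C) = n·c(φ,C).
- If C lies in a periodic piece, let k(φ,C) be the numerator of c(φ,C) in lowest terms.

**Theorem A.** *Suppose that k(φ,C) ≥ 2 for every component C of ∂S. Then ξ is universally tight. If φ is not periodic, the open book supports a contact form with no contractible closed Reeb orbit.*

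**Corollary B.** *These conclusions hold whenever*

$$c(\varphi,C)\in(0,\infty)\setminus\{1,\tfrac12,\tfrac13,\dots\}\qquad\text{for every }C.$$

*In particular, they hold whenever all coefficients exceed 1.*

The range is optimal. For every excluded rational number r, some overtwisted open book has all its coefficients equal to r (§6). The exception for periodic monodromy is necessary, since π₁(M) can then be finite.

A Birkhoff section of a flow is *positive* if its boundary is nonempty and the boundary orientation agrees with the flow. Our proof also gives the following.

**Theorem C.** *If a pseudo-Anosov flow on a closed oriented 3-manifold has a positive Birkhoff section, then the associated rational open book supports a hypertight contact structure.*

### Previous results

The best earlier tightness criteria that I know are these; see also the survey [EV].

- Honda, Kazez and Matić [HKM2] treated connected binding and pseudo-Anosov monodromy with c ≥ 1, using taut foliations.
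- Colin and Honda [CH2] settled the periodic case. For pseudo-Anosov monodromy with k ≥ 2 at every boundary component they proved tightness, together with results on universal tightness.
- Ito and Kawamuro [IK2] proved tightness for arbitrary monodromy when S is planar and all coefficients exceed 1.

Wand's theorem on Legendrian surgery [W] transfers tightness from pseudo-Anosov monodromies to some reducible ones. However, the Dehn twist needed for this can change a coefficient by as much as 1. Baldwin and Etnyre [BE] showed that for disconnected binding, no lower bound on the coefficients makes ξ a deformation of a taut foliation.

Less was known about hypertightness. Colin and Honda use a sequence of contact forms, each of which excludes holomorphic planes up to a bounded number of returns to the page [CH2, §8]. The pseudo-Anosov map itself can have nonzero flux, and then it is not a Reeb return map [CHL].

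Zung [Z2] blew up pseudo-Anosov flows to obtain hypertight *stable Hamiltonian* structures. For positive Birkhoff sections he also proved tightness of the contact structure. On rational homology spheres there is no flux obstruction, and I regard that case of Theorem C as his. Other constructions of hypertight structures use incompressible tori [CH1] or foliations without invariant transverse measures [Z1].

Two things are new here:

1. We obtain hypertightness of the contact structure with no homological assumption.
2. We cover all reducible monodromies, with the optimal range of coefficients. In particular, the theorem of [IK2] holds in every genus, with universal tightness as its conclusion.

### Method

The key idea comes from [IK1, §§3, 5, 7]. There one takes an embedded surface punctured by the binding and removes its inessential arcs. The arcs at each puncture must turn by a total amount given by the twist coefficient. An Euler characteristic count then finds a puncture at which they cannot turn that much. The same paper shows that single arcs control the twisting, including for closed braids.

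A contractible Reeb orbit bounds only a singular disc. In §2 we carry out the count for singular discs, measuring turning in prongs. In §3 we show that the count applies to every return map that traps a certain finite family of arcs. We construct the arcs in §4. They leave enough freedom to cancel the flux, which we do in §5.

## 2. The count for singular discs

Let a group G act on a set Ω, and let 𝓛 ⊂ Ω be an invariant subset. Suppose that each L ∈ 𝓛 has an element m_L ∈ G fixing it, with g m_L g⁻¹ = m_{gL}. Let N be the subgroup generated by all the m_L. Put N_x = ⟨m_x⟩ for x ∈ 𝓛, and N_x = {1} for other x ∈ Ω.

Suppose that for each L ∈ 𝓛 we have integers d_L(x,y), defined for x,y ∈ Ω∖{L}, with the following properties.

- **(D1)** d_L(x,y) + d_L(y,z) = d_L(x,z), and d_{gL}(gx,gy) = d_L(x,y).
- **(D2)** d_L(x,m_L x) = k_L, where k_L ≥ 2 is independent of x.
- **(D3)** If L, L′ and x are distinct, then d_L(x,L′) = 0 or d_{L′}(x,L) = 0.
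- **(D4)** For fixed x and y, only finitely many L have |d_L(x,y)| ≥ 2.

Property (D3) is a Behrstock-type inequality with no error term, and the setting resembles the rotating families of [DGO].

**Proposition 2.1.** *For every x ∈ Ω, the stabilizer of x in N is N_x.*

**Proof.** Suppose not.

**Step 1: remove inessential arcs.** Let Σ be an oriented sphere with punctures v₀,…,v_n. A *cusp* is a component of the preimage, in the universal cover, of a small punctured disc about some v_i. Write γ_v for the positive generator of the stabilizer of a cusp v.

A *diagram* consists of such a Σ, a homomorphism ρ: π₁Σ → G, and a ρ-equivariant labelling of the cusps by elements of Ω. We require two conditions:

- A cusp v over v_i, with i ≥ 1, has a label L ∈ 𝓛, and ρ(γ_v) = m_L^{e_i} for some integer e_i.
- A cusp v over v₀, with label x, has ρ(γ_v) ∉ N_x.

Writing a counterexample to the proposition as a product of powers of the m_L gives a diagram. Choose a diagram with n minimal.

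Every e_i is nonzero, since otherwise we could fill in v_i. Clearly n ≠ 0. If n = 1, then m_L^{e_1} fixes some x ≠ L. This is impossible, because d_L(x,m_L^{e_1}x) = e₁k_L. So n ≥ 2.

Call an embedded arc between two different punctures *inessential* if the two ends v, v′ of one of its lifts have the same label L. There is no such arc. Indeed, L would lie in 𝓛, and a loop around the arc would map to the product of ρ(γ_v) and ρ(γ_{v′}). This product fixes L. It belongs to ⟨m_L⟩ exactly when neither end lies over v₀. Collapsing the arc to one puncture with label L would therefore give a smaller diagram.

Triangulate Σ as the double of a triangulated (n+1)-gon. There are **2n − 2 triangles**, each with three different punctures as vertices. Every lifted triangle has three distinct labels. We will reach a contradiction by assigning two triangles to each of v₁,…,v_n, with no triangle used twice.

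**Step 2: a triangle has at most one centre.** Consider a lifted triangle with labels x, y, z. Call L ∈ 𝓛 a *centre* of it in either of the following cases:

- L is one of the labels, say x, and d_L(y,z) ≠ 0. We call this a *vertex centre*.
- L is not one of the labels, and d_L is nonzero on all three pairs of labels. We call this an *interior centre*.

For distinct L, L′ ∈ 𝓛 put

$$E(L,L')=\{L\}\cup\{y\ne L: d_L(y,L')\ne0\}.$$

By (D3), the sets E(L,L′) and E(L′,L) are disjoint. If L is a centre, then E(L,L′) contains at least two of the three labels. So L and L′ cannot both be centres.

**Step 3: an order on each edge.** Let I(x,y) be the set of L ∈ 𝓛∖{x,y} with d_L(x,y) ≠ 0. Take distinct L, L′ ∈ I(x,y). Each of the disjoint sets E(L,L′) and E(L′,L) contains at least one of x and y, and hence exactly one. Write L < L′ if x ∈ E(L,L′). Then

$$L<L'\iff d_L(x,L')\ne0\iff d_L(L',y)=0\iff d_{L'}(x,L)=0.\tag{1}$$

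Exactly one of L < L′ and L′ < L holds. Exchanging x and y reverses the relation.

The relation is transitive. If L < L′ < L″, then d_{L′}(L,L″) = d_{L′}(x,y) ≠ 0. So L ≠ L″, and (D3) gives d_L(L′,L″) = 0. Hence d_L(x,L″) ≠ 0.

In a triangle with labels x, y, z, say that L *belongs to the corner x* if L ∈ I(x,y), L ≠ z and d_L(y,z) = 0. In that case d_L(x,z) = d_L(x,y). Every element of I(x,y) belongs to the corner x, belongs to the corner y, or is the centre. We need three facts.

(a) The elements of the corner x have the same order in I(x,y) as in I(x,z). This follows from the first equivalence in (1).

(b) They form an initial segment of I(x,y). To see this, let L belong to the corner x and let L′ < L. By (1), d_L(x,L′) = 0 and d_{L′}(L,y) = 0. Hence d_L(L′,z) ≠ 0. So L′ ≠ z, and (D3) gives d_{L′}(L,z) = 0. Thus d_{L′}(y,z) = 0.

(c) If x is the centre, then nothing belongs to the corner x. For an element L of that corner, (D3) would give d_x(y,L) = d_x(z,L) = 0, and so d_x(y,z) = 0.

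**Step 4: an embedded graph.** On each lifted edge with labels x and y, mark one point for each L with |d_L(x,y)| ≥ 2. Place the points equivariantly and in the order above. By (D4), each edge has finitely many.

In each triangle, draw the following arcs.

- For each marked L belonging to a corner, join its two marked points.
- If a vertex centre has a marked point on the opposite edge, join that point to the vertex.
- If an interior centre has marked points, join them to one new interior point, called a *hub*.

By (a)–(c), arcs belonging to different L can be drawn disjointly. Drawing them equivariantly gives a finite graph Γ embedded in the sphere. Every marked point has valence two. Along a lifted path in Γ whose interior avoids the punctures, the element L is constant. Any cusp at an end of such a path has label L.

**Step 5: the count.** Fix i ≥ 1 and a cusp over v_i with label L. Give each corner at this cusp the weight d_L(y,z), where y and z are the other two labels in positive order. By (D1) and (D2), the weights around v_i add up to e_i k_L. This has absolute value at least 2.

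If at least two corners at v_i have nonzero weight, assign two of the corresponding triangles to v_i.

Otherwise exactly one corner has nonzero weight, and that weight has absolute value at least 2. Assign its triangle to v_i. In this case v_i has valence one in Γ. Follow Γ from v_i to the first hub or puncture. Reaching a puncture would give an inessential arc, so we reach a hub. Assign the triangle containing this hub to v_i as well.

Two punctures cannot reach the same hub in this way, since their paths would together form an inessential arc. By Step 2, no triangle has been assigned twice. Hence 2n ≤ 2n − 2, a contradiction. ∎

## 3. Walls exclude contractible orbits

Let P be a compact connected oriented surface with a pseudo-Anosov map Φ. Call the expanded foliation *horizontal* and the contracted foliation *vertical*. Fix a nonempty Φ-invariant set 𝒞 of boundary circles.

Let P̃ be the universal cover. We call its boundary components *lines*, and we write 𝓛 for the set of lines over 𝒞. For L ∈ 𝓛, let U_L be the set of horizontal prongs at L. The boundary orientation orders U_L like ℤ, and we write u+1 for the successor of u.

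Let F be any diffeomorphism isotopic to Φ, and let X = P×[0,1]/(x,1)∼(F(x),0) be its mapping torus. The group G = π₁X acts on P̃×ℝ by maps

$$(x,t)\mapsto(gx,\ t-j),$$

where g is a lift of F^j. We call j the *degree*. Thus G acts on P̃. Through the isotopy to Φ, it also acts on the prongs, preserving their order.

Choose a filling slope, different from the boundary slope of P, on each torus over 𝒞. For L ∈ 𝓛, let m_L be the primitive element of positive degree in the stabilizer of L that represents this slope. It shifts U_L by an integer k_L. The filled manifold M_P has fundamental group G/N, where N is generated by the m_L.

If P is an outer piece of an open book and the slopes are the meridians, then m_L corresponds to the lift of φ that fixes L pointwise. By the definition of the twist coefficient, k_L = k(φ,C).

**Definition.** A *wall system* for F is a finite set A of disjoint, oriented, essential, properly embedded arcs with ends on 𝒞 that satisfies (W1) and (W2) below. The lifts of the arcs are called *walls*. The initial point of a wall is its *near end*, and the terminal point is its *far end*.

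- **(W1)** The walls starting on L are labelled w_u^− and w_u^+, for u ∈ U_L, equivariantly under π₁P. Their near ends occur in the order …, w_u^−, w_u^+, w_{u+1}^−, ….

Let H_u^± be the closed half of P̃ that is bounded by w_u^± and contains w_u^∓. We call it the *inner side* of the wall.

- **(W2)** gH_u^± ⊂ H_{gu}^± for every g ∈ G of degree 1.

**Proposition 3.1.** *Suppose that F has a wall system and that every k_L ≥ 2. Then:*

1. *No closed orbit of the suspension flow of F is contractible in M_P.*
2. *The cores of the filling solid tori have infinite order in π₁M_P.*
3. *The boundary tori of M_P are π₁-injective.*

For F = Φ such conclusions are familiar from essential laminations [GO]. The point here is that F may have many more orbits than Φ.

**Proof.** Let Ω consist of all points and all lines of P̃. We construct functions d_L satisfying (D1)–(D4).

For t ∈ ℤ choose g of degree t, and put H_u^±(t) = g⁻¹H_{gu}^±. This does not depend on g. We call the bounding arcs the *walls at time t*. By (W2),

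$$H_u^\pm(t)\subset H_u^\pm(t+1).$$

For a point y, let π_L^t(y) be the largest u ∈ U_L with y ∈ H_u^−(t). It exists because the walls at time t are disjoint and locally finite. It is nondecreasing in t. As a function of y, it is locally constant away from the time-t walls starting on L.

Suppose that π_L^0(y) = u. Then y ∉ H_{u+1}^−(0), so y ∈ H_{u+1}^+(0). For t ≥ 0 it follows that y ∈ H_{u+1}^+(t), which is disjoint from H_{u+2}^−(t). Hence π_L^t(y) is eventually constant. Its limit π_L(y) satisfies

$$\pi_L(y)-\pi_L^0(y)\in\{0,1\},\qquad \pi_{gL}(gy)=g\,\pi_L(y)\quad(g\in G).\tag{2}$$

Let K ≠ L be a line. The pair (L,K) determines an essential homotopy class of arcs in P. Its images under the powers of Φ are pairwise distinct, so only finitely many of them occur in A. Therefore

$$\text{for large }t,\text{ no wall at time }t\text{ runs from }L\text{ to }K.\tag{3}$$

It follows that π_L is constant on K. Call this value π_L(K), and define

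$$d_L(x,y)=\pi_L(y)-\pi_L(x).$$

Properties (D1) and (D2) follow from (2). To check (D3) and (D4), we may take x and y to be points.

For (D3), let Z_L be the union of L and the time-t walls starting on L. Define Z_{L′} in the same way. By (3), these closed connected sets are disjoint for large t. Follow a path from x until it first meets their union, say in Z_{L′}. The path together with Z_{L′} is connected and misses Z_L. So π_L^t takes the same value at x as on L′. For large t this gives d_L(x,L′) = 0.

For (D4), suppose that |d_L(x,y)| ≥ 2. Then π_L^0(x) ≠ π_L^0(y) by (2). So a fixed path from x to y meets a time-0 wall starting on L. That path meets only finitely many walls.

Now apply Proposition 2.1. A closed orbit is represented by an element of nonzero degree that fixes a point of P̃. Such an element is not in N, which proves (1). The peripheral subgroups of G are the stabilizers of lines. The stabilizer of L ∈ 𝓛 meets N in ⟨m_L⟩, and the stabilizer of any other line meets N trivially. This proves (2) and (3). ∎

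## 4. Construction of walls

We keep the notation P, Φ, 𝒞 and G. Given angular coordinates θ ∈ ℝ/ℤ on the circles of 𝒞, call a map between these circles *rigid* if it has the form θ ↦ θ + constant.

**Lemma 4.1.** *There are arcs A satisfying (W1), positively oriented angular coordinates on 𝒞, and a diffeomorphism isotopic to Φ and rigid on 𝒞, such that the resulting action of G has the following properties.*

1. *Each g sends the near end of w_u^± to the near end of w_{gu}^±.*
2. *An element that preserves L and shifts U_L by j translates L by j/n. Here n is the number of prongs at the circle under L.*
3. *If g has degree 1, then the far end of g(w_u^±) lies in H_{gu}^± ∖ w_{gu}^±.*

**Proof.** Regard the boundary circles of P as punctures, and use the singular flat metric of Φ. The map Φ multiplies horizontal lengths by λ > 1 and vertical lengths by 1/λ. No horizontal or vertical segment has both ends at singularities or punctures. Every half-leaf that does not end at such a point is dense [FM].

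The metric completion P* of the universal cover is CAT(0). It has one added point p_L for each line L. Nonsingular leaves are geodesic lines, and so is the union of any two horizontal prongs at p_L. We use two consequences.

- **(F1)** A nonsingular vertical leaf meets the union of the horizontal prongs at p_L at most once. These prongs divide P* into sectors, each bounded by two consecutive prongs.
- **(F2)** A geodesic quadrilateral with four right angles bounds a flat rectangle [BH, II.2.11].

*Slits and connectors.* An *R-slit* is the initial segment of length R of a horizontal prong at a puncture in 𝒞. We call its other endpoint its *tip*. Choose R so that:

- every tip lies on a nonsingular vertical leaf;
- whenever two tips in P* are joined by a vertical segment, their prongs point to the same side of that segment.

Only countably many R are excluded. For the second condition, (F2) shows that a given pair of prongs can violate it for at most one R.

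Cut along all R-slits, and blow up the remaining punctures to circles. The result P_R is a copy of P. A circle of 𝒞 with n prongs now has length 2nR. Let θ be arc length divided by 2nR, so that consecutive tips are 1/n apart.

Shrinking the slits linearly identifies P_{λR} with P_R, compatibly with θ. Composing Φ: P_R → P_{λR} with this identification gives a map that is rigid on 𝒞 and satisfies (2).

From each tip, travel vertically in each of the two directions until you first meet a slit. Call the resulting oriented segments *connectors*. They are our provisional walls. The inner side of a lifted connector is the side containing the continuation of its initial prong beyond the tip. By (F1), its two ends lie on different lines.

An element g of degree 1 takes a connector for R at the prong u to the corresponding connector for R′ = λR at gu. So we compare these two scales.

**Claim.** *Let w and w₁ be the connectors for R and R′ that leave the same prong u on the same side. Under the identification above, the far end of w₁ lies strictly on the inner side of w, with one exception. In the exceptional case the two far ends coincide, both connectors join two tips, and the connectors have the same length.*

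Write w = [z,z′] and w₁ = [z₁,z₁′]. Suppose that they start on L and end on K and K₁ respectively. The points z and z₁ lie on u, at distance R′ − R from each other.

Suppose first that K₁ ≠ K. View w₁ as a path in the universal cover of P_R. It starts on the inner side of w and does not meet w. If z₁′ is not on an R-slit, extend w₁ along the prong through z₁′, back to the tip of the R-slit. This extension has length at most R′ − R.

If the extension met w, then (F2) would force the meeting point to be that tip. But w meets slits only on L and K. So the extended path reaches K₁ without meeting w. Since K₁ is neither K nor L, all of K₁ lies strictly on the inner side of w.

Suppose now that K₁ = K. By (F1), the path z′, z, z₁, z₁′ lies in one closed sector at p_K. The boundary of this sector is a geodesic line containing z′ and z₁′. By (F2), the four points bound a rectangle.

Give that geodesic line the arc length coordinate x that vanishes at p_K and increases towards the inner side of w. Then x(z₁′) = x(z′) + R′ − R and x(z′) ≤ R. Hence

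$$\frac{x(z_1')}{R'}-\frac{x(z')}{R}=\frac{(R'-R)\,(R-x(z'))}{RR'}\ \ge 0 .$$

The two ratios on the left are the positions of the far ends after the identification. Equality holds only if x(z′) = R, which is the exceptional case. This proves the claim.

*Two perturbations.* Two connectors have disjoint interiors unless they are the two orientations of one segment joining two tips. By the choice of R, one of these orientations then has type + and the other has type −.

Translate every connector horizontally to its outer side, by ε for type + and by 2ε for type −. For small ε the connectors become disjoint, with distinct endpoints. They satisfy (W1) and (1). The strict cases of the claim remain strict, and in the exceptional case the far ends still coincide.

Next slide the far end of each connector w towards its inner side by ε′|w| in the coordinate θ. Here |w| is its vertical length, and ε′ is much smaller than ε. In the exceptional case we have |w_{gu}^±| = |w_u^±|/λ. Since g is rigid on the boundary, the far end of g(w_u^±) moves further inwards than the far end of w_{gu}^±. So (3) now holds in all cases.

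Only finitely many conditions are involved modulo π₁P, so ε and ε′ can be chosen uniformly. Finally, smooth the arcs and the map, keeping them fixed on 𝒞. ∎

Let P̂ be P with an end [0,∞)×C attached along each C ∈ 𝒞. Use coordinates (s,θ) on the ends.

**Lemma 4.2.** *There is a diffeomorphism f of P̂ in the mapping class of Φ, and a family A of disjoint arcs, radial in the ends, with the following properties.*

1. *Conditions (W1) and (W2) hold.*
2. *On s ≥ 1, the map f has the form (s,θ) ↦ (s,θ + constant), with the translations of Lemma 4.1(2). It has finite order there and near ∂P̂.*
3. *There are thin disjoint strips in {s > 1} about the far ends of A, meeting A only in those ends, such that (W2) also holds for f∘h whenever h is a diffeomorphism compactly supported in the strips.*

**Proof.** Start with Lemma 4.1. Perturb the map slightly near the boundary, so that the image of each near end moves strictly to the inner side. For g of degree 1, both ends of g(w_u^±) now lie in H_{gu}^± ∖ w_{gu}^±.

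Choose a hyperbolic metric on P with geodesic boundary. Straighten A relative to its endpoints. Then isotope the map relative to the boundary so that the image of A is also geodesic. The half H_{gu}^± is convex. So g(w_u^±) lies in it and misses w_{gu}^±, and we obtain (W2).

These are finitely many disjointness conditions on compact arcs, so they survive C⁰-small changes. We may therefore assume that the map is a product near 𝒞 and that the arcs are radial there. The other boundary circles are disjoint from A, and we can make the map have finite order near them.

Extend the arcs radially. On 0 ≤ s ≤ 1, extend the map by preserving s and interpolating convexly from the perturbed boundary map back to the rigid one. Use the rigid map for s ≥ 1.

During this interpolation, the images of near ends stay weakly on the inner side. The images of far ends stay strictly on the inner side, because the perturbation was small. This proves (1) and (2).

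For (3), the lift of h supported in the lifted strips can enlarge H_u^± only within the strip about the far end of w_u^±. If that strip is thin enough, Lemma 4.1(3) shows that its image under g lies in H_{gu}^±. ∎

## 5. The contact form

We prove Theorems A and C together.

For Theorem C, let S be a component of the Birkhoff section. Its return map is pseudo-Anosov [Fr, Br], so the only piece is S itself. The meridian of a p-pronged boundary orbit crosses its unstable half-leaves p times. Thus |k_L| = p ≥ 2. Positivity of the section says that k_L > 0; the signs are displayed in Step 4.

**Step 1: a model for the monodromy.** Attach ends to S to obtain Ŝ. On each pseudo-Anosov outer piece use Lemma 4.2, taking 𝒞 to be the circles that belong to ∂S. Let A be the union of the resulting arc systems. On each periodic outer piece use a diffeomorphism of finite order, extended rigidly over the ends. Extend these maps to a diffeomorphism f of Ŝ in the free isotopy class of the monodromy.

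Let Z be the union of the ends {s ≥ 1}, the periodic outer pieces together with their ends, and small invariant collars of the remaining boundary circles of outer pieces. Then f^q is the identity on Z for some q ≥ 1.

Choose a 1-form β₀ with dβ₀ > 0 that equals s dθ on s ≥ 1, as in [TW]. Put

$$\beta=\frac1q\sum_{j=0}^{q-1}(f^j)^*\beta_0 .$$

Then dβ > 0, and β = s dθ on s ≥ 1. Also f*β = β on Z.

**Step 2: cancel the flux across each arc.** Let θ_a be the angle of the far end of a ∈ A. In its strip define

$$h(s,\theta)=\bigl(s,\ \theta+\zeta_a(s)\,\kappa(\theta-\theta_a)\bigr).$$

Here κ is a fixed narrow bump function with κ(0) = 1, and ζ_a is compactly supported in an interval (1,ℓ). Outside the strips, h is the identity. It is a diffeomorphism as long as |ζ_a| stays below a positive constant that does not depend on ℓ.

Replacing f by f₁ = f∘h changes ∫_a(f*β − β) by

$$\int s\,\zeta_a'(s)\,ds=-\int\zeta_a(s)\,ds .$$

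By taking ℓ large, we can give this any prescribed value, independently for each a. So we may arrange that the form γ = f₁*β − β satisfies

$$\int_a\gamma=0\qquad\text{for every }a\in A.$$

By Lemma 4.2(3), the map f₁ still satisfies (W2).

Since these integrals vanish, there is a function v such that γ − dv vanishes on vectors tangent to A. We take v to be compactly supported in a small neighbourhood of A within {s < ℓ}.

**Step 3: the mapping torus.** Let σ: [0,1] → [0,1] be a smooth function that equals 0 near 0 and 1 near 1. For a large constant Λ, define a form on Ŝ×[0,1] by

$$\alpha=\beta+\sigma(t)\gamma+\bigl(\Lambda+\sigma'(t)v\bigr)\,dt .$$

It descends to the mapping torus of f₁. Let ω_t be the positive area form (1−σ)dβ + σf₁*dβ. Then

$$d\alpha=\omega_t+\sigma'(t)\,dt\wedge(\gamma-dv).$$

The kernel of dα is spanned by ∂_t + Y_t, where

$$\iota_{Y_t}\omega_t=-\sigma'(t)(\gamma-dv).$$

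The field Y_t is compactly supported and does not depend on Λ. So α(∂_t + Y_t) > 0 for large Λ. Thus α is a positive contact form, and its Reeb field is a positive multiple of ∂_t + Y_t.

Since γ − dv vanishes on vectors tangent to A, the field Y_t is tangent to A. It vanishes on s ≥ ℓ, on the periodic outer pieces, and on the circles separating outer pieces from the rest of Ŝ.

Let ψ_t be the flow of Y_t. The Reeb return map is F = f₁∘ψ₁. The lifted isotopy ψ_t preserves every wall and both of its sides. Therefore **F preserves each outer piece and has a wall system on each pseudo-Anosov outer piece**, truncated at s = ℓ.

**Step 4: add the binding.** Each component of the region s ≥ ℓ in the mapping torus is a product [ℓ,∞)×T with T a torus. On it, α = s dθ + Λ dt.

The meridian element has degree b ≥ 1 and translates the lifted end by some amount τ. For an ordinary open book, b = 1 and τ = c(φ,C). In Theorem C, τ = k_L/n. In both cases τ > 0.

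The meridian, suitably oriented, has dθ-period −τ and dt-period b. Choose linear coordinates x,y ∈ ℝ/ℤ on T in which it is the y-circle. After choosing the sign of x, we have

$$d\theta=\tau'dx-\tau\,dy,\qquad dt=b'dx+b\,dy,\qquad D:=\tau'b+\tau b'>0$$

for some constants τ′ and b′.

Increase Λ so that bΛ/τ > ℓ on every end. Cut the end off at s = bΛ/τ, and collapse the y-circles there. With r² = bΛ − τs we obtain

$$\alpha=\frac{D\Lambda-\tau'r^2}{\tau}\,dx+r^2\,dy .$$

This is a smooth contact form on the resulting solid torus, with polar coordinates (r,2πy) on the meridian discs. Its Reeb field and the direction of the boundary of a page are, respectively,

$$\frac{\tau\,\partial_x+\tau'\,\partial_y}{D\Lambda}\qquad\text{and}\qquad\frac{b\,\partial_x-b'\,\partial_y}{D}.$$

Their x-components have the same sign precisely because τ > 0.

We have filled along the meridians, so the closed manifold is M with its given open book. The Reeb field is positively transverse to the pages and positively tangent to the binding. Hence the open book supports α. Every closed orbit in one of the solid tori is homotopic to a positive power of its core.

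**Step 5: no orbit is contractible.** Assume that the monodromy is not periodic. Cut M along the tori swept out by the circles that separate outer pieces from the rest of S. These tori are invariant under the Reeb flow. We show that each resulting part has π₁-injective boundary and contains no orbit that is contractible in that part.

*A pseudo-Anosov outer piece.* This follows from Proposition 3.1 and the last sentence of Step 4.

*A periodic outer piece P.* Here the Reeb orbits are the fibres of a Seifert fibration. The binding component at C is a fibre of multiplicity k(φ,C) ≥ 2. The base orbifold is obtained from P/⟨f⟩ by capping each circle that comes from ∂S with a disc containing one cone point of that order.

Since P ≠ S, this Seifert manifold has nonempty boundary, so its fibres have infinite order. If its boundary were compressible, it would be a solid torus. Its base would then be a disc with at most one cone point. This would make P/⟨f⟩ an annulus without cone points, contradicting χ(P) < 0.

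*The remaining parts.* These are mapping tori of surfaces with no disc components, so their boundary tori are π₁-injective. Every closed orbit in them has positive degree over the circle.

By van Kampen's theorem for graphs of groups, the fundamental group of each part injects into π₁M. Every orbit lies in one part. So α has no contractible closed orbit. This proves Theorem C and the second assertion of Theorem A.

**Step 6: universal tightness.** Hofer [Ho] proved that every contact form for an overtwisted structure on a closed 3-manifold has a contractible closed Reeb orbit. In the nonperiodic case, the pullback of α to a finite cover has no such orbit. So all finite covers are tight.

The group π₁M is residually finite, by [He] and geometrization. An overtwisted disc in the universal cover would therefore embed in some finite cover. Hence ξ is universally tight.

If φ is periodic, Steps 1–4 give a contact form whose Reeb orbits are the fibres of a Seifert fibration of M. Contact structures transverse to a Seifert fibration of a closed oriented 3-manifold are universally tight [LM]. This completes the proof of Theorem A. ∎

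**Proof of Corollary B.** If c(φ,C) > 0, then k(φ,C) is a positive integer. If that integer is 1, then c(φ,C) has the form 1/n. ∎

## 6. Sharpness

For each rational number r excluded from Corollary B, known examples give an overtwisted open book with all coefficients equal to r.

- **r = 0.** The open book of the figure-eight knot has coefficient 0. It is not right-veering, so it is overtwisted [HKM1].
- **r = 1/n with n ≥ 2.** The (n,1)-cable of that knot has coefficient 1/n [KR]. It supports the same contact structure [BEV].
- **r < 0.** Write r = −p/n with p ≥ 1 and n ≥ 2. Take the (−p)th power of the preceding monodromy. Its coefficient is r, so it is overtwisted [HKM1].
- **r = 1.** Take the four-holed sphere with boundary curves a, b, c, d, and let e be a curve separating two of them from the other two. The product of Dehn twists T_aT_bT_cT_dT_e^{−2} has all four coefficients equal to 1. It is overtwisted by Lisca's theorem [Li].

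Thus ℚ_{>0} ∖ {1, 1/2, 1/3, …} is the largest set of rational numbers with the property that every open book whose coefficients all lie in the set is tight.
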